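\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\LL{{\cal L}}
\def\EE{{\cal E}}
\def\sF{{\sf F}}
\def\sJ{{\sf J}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Heat kernel estimates for $\Delta^{\alpha/2}$ under critical\\ gradient perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $\alpha\in(1,2)$, we determine all locally integrable drifts $b$ for which $\Delta^{\alpha/2}+b\cdot\nabla$ has a heat kernel comparable to the $\alpha$-stable density, either on a bounded time interval or for all time. The global estimate holds if and only if there is an invariant density $m$, bounded between positive constants, such that $mb\in\dot B^{1-\alpha}_{\infty,\infty}$. For every $\alpha\in(0,2)$, we also prove sharp two-sided estimates for time-dependent divergence-free drifts of arbitrary size in critical Besov spaces. These include the BMO drift of the critical surface quasi-geostrophic equation.
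\end{abstract}

\section{Introduction}

Let $d\ge1$ and $\alpha\in(0,2)$, and let $Z$ be the isotropic $\alpha$-stable process on $\R^d$. For a smooth bounded vector field $b$, the equation
\begin{equation}\label{e:sde}
dX_t=b(t,X_t)\,dt+dZ_t
\end{equation}
defines a Markov process with generator $\LL^b=\Delta^{\alpha/2}+b\cdot\nabla$. Here
$$
\Delta^{\alpha/2}f(x)={\rm p.v.}\int_{\R^d}(f(x+z)-f(x))J(z)\,dz,\qquad J(z)={\cal A}|z|^{-d-\alpha},
$$
and ${\cal A}={\cal A}(d,\alpha)$ is the normalizing constant. By \cite{BG}, the density of $Z_t$ is comparable to
$$
\varrho(t,z):=\frac{t}{(t^{1/\alpha}+|z|)^{d+\alpha}} .
$$
This paper is concerned with two questions. For exactly which drifts is the heat kernel of $\LL^b$ comparable to $\varrho$? And does a two-sided estimate hold for large divergence-free drifts of critical regularity, such as those of fluid dynamics?

For $\alpha\in(1,2)$, Bogdan and Jakubowski \cite{BJ} proved comparability on bounded time intervals when $b$ is in a Kato class. Chen and Hu \cite{CH} treated $\Delta+a^\alpha\Delta^{\alpha/2}$ under Kato class gradient perturbation. The Kato class is still described in \cite{KY} as essentially the largest class of general drifts with such bounds. It does not, however, take cancellation into account. Jakubowski \cite{J} obtained global comparability for divergence-free drifts in a critical Morrey space, provided that the norm is small. Subcritical distributional drifts were studied in \cite{F}. For $\alpha\le1$, two-sided estimates are known for H\"older drifts of exponent larger than $1-\alpha$; see \cite{XZ,MZ}. In \cite{MZ} the estimate is centered along a mollified flow.

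Large critical divergence-free drifts are out of reach of these perturbative results. For them, H\"older continuity of solutions was proved by Caffarelli and Vasseur \cite{CV} when $\alpha=1$ and $b\in L^\infty_t{\rm BMO}$, and in \cite{CW,DS} for other $\alpha$. Maekawa and Miura \cite{MM1,MM2} constructed fundamental solutions and proved upper bounds; see also \cite{NNSW}. For the Laplacian, two-sided bounds are due to Osada \cite{O} and to Qian and Xi \cite{QX}. To our knowledge, for $\alpha<2$ neither a matching lower bound for large critical drifts nor a necessary and sufficient condition on $b$ was known.

We turn to the precise statements. For a tempered distribution $f$ and $r>0$, put
$$
f^{(r)}:=G_r*f,\qquad G_r(x):=(4\pi r^2)^{-d/2}e^{-|x|^2/(4r^2)} .
$$
For $\alpha>1$, the space $\dot B^{1-\alpha}_{\infty,\infty}$ consists of those $f$ with $\sup_{r>0}r^{\alpha-1}\|f^{(r)}\|_\infty<\infty$. It contains every $f$ with $\int_{B(x,r)}|f|\le cr^{d+1-\alpha}$ for all $x$ and $r$, which is the Morrey condition of \cite{J}. If $b\in L^1_{loc}(\R^d;\R^d)$, then $\LL^bf\in L^1(\R^d)$ for $f\in C_c^\infty(\R^d)$.

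\begin{defn}\label{D:1}\rm
Let $b\in L^1_{loc}(\R^d;\R^d)$. A Markov transition density $p(t,x,y)$ is called a {\it heat kernel of $\LL^b$} if its transition operators $P_t$ form a strongly continuous semigroup on $L^1(\R^d)$ and
\begin{equation}\label{e:gen}
P_tf-f=\int_0^tP_s\LL^bf\,ds\quad\text{in }L^1(\R^d),\qquad t>0,\ f\in C_c^\infty(\R^d).
\end{equation}
\end{defn}

The kernels of \cite{BJ} are of this type; see \cite[Theorem 2.5]{CKS}. Unless a continuous version is specified, bounds on densities are meant for every $x$ and almost every $y$. Our first theorem answers the first question. When $T=\infty$, we read $1/T$ as $0$.

\begin{thm}\label{T:char}
Let $\alpha\in(1,2)$, $T\in(0,\infty]$ and $b\in L^1_{loc}(\R^d;\R^d)$. The following are equivalent.
\begin{enumerate}
\item[\rm(i)] There are a heat kernel $p$ of $\LL^b$ and a constant $C_1\geq 1$ such that
\begin{equation}\label{e:two}
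C_1^{-1}\varrho(t,y-x)\le p(t,x,y)\le C_1\varrho(t,y-x)\qquad\text{for } 0<t\le T .
\end{equation}
\item[\rm(ii)] There are a Borel function $m$ and a constant $\Lambda\geq 1$ such that $\Lambda^{-1}\le m\le\Lambda$, the distribution $mb$ is tempered, and
\begin{equation}\label{e:cond}
\|\Delta^{\alpha/2}m-\dv(mb)\|_\infty\le\frac\Lambda T,\qquad
\|(mb)^{(r)}\|_\infty\le\Lambda r^{1-\alpha}\quad\text{for }0<r\le T^{1/\alpha}.
\end{equation}
\end{enumerate}
Each of $C_1$ and $\Lambda$ can be chosen to depend only on $d$, $\alpha$ and the other.
\end{thm}

For divergence-free drifts the criterion becomes explicit, and the upper bound implies the lower bound.

\begin{cor}\label{C:div}
Let $\alpha\in(1,2)$, and let $b\in L^1_{loc}(\R^d;\R^d)$ satisfy $\dv b=0$. The following are equivalent.
\begin{enumerate}
\item[\rm(a)] $b\in\dot B^{1-\alpha}_{\infty,\infty}$.
\item[\rm(b)] $\LL^b$ has a heat kernel that preserves Lebesgue measure and satisfies \eqref{e:two} for all $t>0$.
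\item[\rm(c)] $\LL^b$ has a heat kernel that preserves Lebesgue measure and satisfies the upper bound in \eqref{e:two} for all $t>0$.
\end{enumerate}
\end{cor}

Thus the smallness assumption of \cite{J} can be removed, and the resulting class of drifts cannot be enlarged.

Now let $\alpha\in(0,2)$ and allow $b$ to depend on time. For $\gamma<1$, define
$$
[b]_\gamma:=\sup_{r>0}r^{1-\gamma}\|\nabla b^{(r)}\|_\infty .
$$
This is the seminorm of $\dot B^\gamma_{\infty,\infty}$. It is the H\"older seminorm, up to equivalence, when $0<\gamma<1$, and $[b]_0\le c\|b\|_{\rm BMO}$. We call $b$ {\it regular} if $b$ and all its spatial derivatives are bounded and continuous on $\R\times\R^d$. For $s<t$, let $\theta_{s,t}(x)$ be the value at time $t$ of the solution of
$$
\dot\xi(r)=b^{(\ell)}(r,\xi(r)),\qquad \xi(s)=x,\qquad\text{where }\ell:=(t-s)^{1/\alpha}.
$$
The next two theorems answer the second question.

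\begin{thm}\label{T:div}
Let $\alpha\in(0,2)$, $q\in(1,\infty]$ and $\gamma=1-\alpha+\alpha/q$. Suppose that $b$ is regular and divergence-free, and that the function $r\mapsto[b(r)]_\gamma$ has norm at most $K$ in $L^q(s,t)$. Then \eqref{e:sde} has a transition density $p(s,x;t,y)$ such that, for all $x,x',y,y'\in\R^d$,
\begin{gather}
C_2^{-1}\varrho(t-s,y-\theta_{s,t}(x))\le p(s,x;t,y)\le C_2\,\varrho(t-s,y-\theta_{s,t}(x)),\label{e:flow}\\
|p(s,x;t,y)-p(s,x';t,y')|\le C_2(t-s)^{-(d+\eta)/\alpha}\big(|x-x'|+|y-y'|\big)^\eta .\label{e:hol}
\end{gather}
The constants $C_2\geq1$ and $\eta>0$ depend only on $d,\alpha,q$ and $K$.
\end{thm}

Since the constants do not involve the smoothness of $b$, the estimates extend to singular drifts. Fix $t\in\R$ and $f\in L^2$. An {\it energy solution} with terminal value $f$ is a weakly continuous map $u:(-\infty,t]\to L^2$, locally square integrable in time with values in $H^{\alpha/2}$, such that
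\begin{equation}\label{e:weak}
(u(s),\phi)=(f,\phi)+\int_s^t\Big((u(r),\Delta^{\alpha/2}\phi)-(b(r),u(r)\nabla\phi)\Big)dr,\qquad s\le t,\ \phi\in C_c^\infty .
\end{equation}
The last pairing is defined in Lemma \ref{L:mult}.

\begin{thm}\label{T:sing}
Let $\alpha\in(0,2)$. Let $b(t)$, $t\in\R$, be divergence-free tempered distributions such that each $b^{(r)}$ is jointly Borel, $b^{(1)}$ is bounded, and $\sup_t[b(t)]_{1-\alpha}\le K$. Then every $f\in L^2$ is the terminal value of exactly one energy solution. This solution is $u(s,x)=\int p(s,x;t,y)f(y)dy$, where $p$ is a Markov transition density that satisfies \eqref{e:flow} and \eqref{e:hol} for all $s<t$. The constants depend only on $d,\alpha$ and $K$.
\end{thm}

The proofs use the scheme of Chen and Hu \cite{CH}, which goes back to \cite{Z,BJ}. One iterates Duhamel's formula, absorbs every term into a single profile by a 3P inequality, and obtains the polynomial lower bound from one jump. A large critical drift cannot be the perturbation in this scheme, so we exchange the roles. The drift stays with the short jumps, and the perturbation is a bounded part of the jump kernel. This is Meyer's decomposition \cite{Me,BGK}; a recent use for kinetic equations is in \cite{AN}.

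The unperturbed evolution is then no longer explicit. All that the series needs from it is an upper bound at time one, together with forward and backward moment bounds that are uniform for short times. We derive these by Davies' weighted form of Nash's method \cite{CKSt,FS}. The use of a positive adjoint solution $m$ as reference measure is familiar from non-divergence form equations \cite{E}. The necessity in Theorem \ref{T:char} comes from a dyadic summation of the kind used in the sewing lemma \cite{G}. Both directions depend on $\alpha<2$: one through $1-\alpha>-\alpha/2$, the other through $2/\alpha>1$.

\begin{rem}\rm
(i) Theorem \ref{T:char} gives drifts that are neither small nor divergence-free. Take $m\in C_b^\infty$ with $\Lambda^{-1}\le m\le\Lambda$, and a divergence-free $\beta\in L^1_{loc}\cap\dot B^{1-\alpha}_{\infty,\infty}$. Put
$$
b=m^{-1}\big(\beta+\nabla(-\Delta)^{\alpha/2-1}m\big).
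$$
Then $\dv(mb)=\Delta^{\alpha/2}m$, and $\|\nabla(-\Delta)^{\alpha/2-1}G_r\|_1=cr^{1-\alpha}$. So \eqref{e:two} holds for all $t>0$, with a constant that involves no modulus of continuity of $m$. On the other hand, $b\in\dot B^{1-\alpha}_{\infty,\infty}$ alone is not sufficient, as the Hardy-type drifts of \cite{KSS} show.

(ii) Let $\Theta\ge0$ be a bounded smooth solution, with regular velocity $b$, of the critical surface quasi-geostrophic equation
$$
\partial_t\Theta+b\cdot\nabla\Theta=\Delta^{1/2}\Theta,\qquad b=\nabla^\perp(-\Delta)^{-1/2}\Theta,\qquad\text{on }\R^2 .
$$
Since $\|b(t)\|_{\rm BMO}\le c\|\Theta(0)\|_\infty$, Theorem \ref{T:div} gives
$$
\Theta(t,y)\asymp\int\varrho(t,y-\theta_{0,t}(x))\Theta(0,x)\,dx,\qquad
\Theta(t,y)\le c\,(1+|y-y'|/t)^3\,\Theta(t,y')
$$
for all $t>0$. The constants depend only on $\|\Theta(0)\|_\infty$.

(iii) Theorem \ref{T:char} does not assert uniqueness of the heat kernel. We also claim no converse to Theorem \ref{T:div} for time-dependent drifts or for $\alpha\le1$.
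\end{rem}

Section 2 sets up the Duhamel series and proves a multiplier estimate. Section 3 treats the operator with truncated jumps. In Section 4 we sum the series and prove Theorem \ref{T:div}. Theorem \ref{T:char} and Corollary \ref{C:div} are proved in Section 5, and Theorem \ref{T:sing} in Section 6.

The letter $c$, with or without a subscript, stands for a positive constant that may change from line to line. We write $f\asymp g$ if $c^{-1}g\le f\le cg$. Inequalities between positive operators are tested on non-negative functions. An asterisk denotes the adjoint with respect to Lebesgue measure, and $(f,g):=\int f\cdot g\,dx$. Finally,
$$
\langle x\rangle:=(1+|x|^2)^{1/2},\qquad \|w\|_{\dot H}:=\|(-\Delta)^{\alpha/4}w\|_2,\qquad \|w\|_H^2:=\|w\|_2^2+\|w\|_{\dot H}^2 .
$$

\section{Preliminaries}

Let $\Phi(z):=\varrho(1,z)=(1+|z|)^{-d-\alpha}$. The triangle inequality gives
\begin{align}
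\Phi(x)&\le(1+|x-y|)^{d+\alpha}\Phi(y),\label{e:peetre}\\
\Phi(x)\Phi(y)&\le2^{d+\alpha}\Phi(x+y)\big(\Phi(x)+\Phi(y)\big).\label{e:3P}
\end{align}
The 3P inequality \eqref{e:3P} implies $\Phi*\Phi\le c\,\Phi$.

Split the jump kernel as
$$
J=J_0+j,\qquad j:=J\wedge{\cal A},\qquad\lambda:=\int j(z)\,dz .
$$
Then $j\asymp\Phi$, and $J_0$ is supported in the unit ball. Let $L_0$ be the operator with jump kernel $J_0$, and set
$$
\sJ f:=j*f,\qquad \LL^0_t:=L_0+b(t)\cdot\nabla,\qquad \EE(w):=\iint(w(x)-w(y))^2J_0(x-y)\,dx\,dy .
$$
We have $\Delta^{\alpha/2}=L_0+\sJ-\lambda$ and $\EE(w)+\|w\|_2^2\asymp\|w\|_H^2$. We will use Nash's inequality
\begin{equation}\label{e:nash}
\|w\|_2^{2+2\alpha/d}\le c\,\|w\|_H^2\,\|w\|_1^{2\alpha/d}.
\end{equation}

Let $b$ be regular, and put $P_{s,t}f(x):=\E[f(X_t)\mid X_s=x]$. Write $Z=Z^0+Z^1$, where $Z^0$ and $Z^1$ are independent L\'evy processes with jump kernels $J_0$ and $j$. Define $Q_{s,t}$ like $P_{s,t}$, with $Z^0$ in place of $Z$.

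Both equations are solved path by path as ordinary differential equations. The solution maps are diffeomorphisms of $\R^d$. On bounded time intervals, their derivatives of positive order, and those of their inverses, have non-random bounds. Moreover, $Z^0$ has moments of all orders. It follows that $Q_{s,t}$ and $Q^*_{s,t}$ are given by finite positive kernels $Q_{s,t}(x,dy)$ and $Q_{s,t}^*(y,dx)$, and that they preserve $C_b^\infty$ and the Schwartz class. On these classes,
\begin{equation}\label{e:kolm}
\partial_sQ_{s,t}f=-\LL^0_sQ_{s,t}f,\qquad
\partial_tQ^*_{s,t}f=\LL^{0*}_tQ^*_{s,t}f,\qquad
\partial_sQ^*_{s,t}f=-Q^*_{s,t}\LL^{0*}_sf .
\end{equation}
These facts are used only qualitatively.

Conditioning on the first jump of the compound Poisson process $Z^1$ gives Duhamel's formula
$$
P_{s,t}=e^{-\lambda(t-s)}Q_{s,t}+\int_s^te^{-\lambda(r-s)}Q_{s,r}\,\sJ\,P_{r,t}\,dr .
$$
Since $Z^1$ has finitely many jumps in $[0,1]$, iteration yields
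\begin{equation}\label{e:series}
P_{0,1}=e^{-\lambda}\Big(Q_{0,1}+\sum_{n=1}^\infty\int_{0<t_1<\dots<t_n<1}Q_{0,t_1}\sJ Q_{t_1,t_2}\cdots\sJ Q_{t_n,1}\,dt_1\cdots dt_n\Big).
\end{equation}
Other time intervals reduce to $[0,1]$ by scaling. If $\tau=t-s$, then $\tau^{-1/\alpha}X_{s+\tau r}$ solves \eqref{e:sde} with drift
\begin{equation}\label{e:scale}
\widetilde b(r,x)=\tau^{1-1/\alpha}b(s+\tau r,\tau^{1/\alpha}x).
\end{equation}

For $h\in L^1$, define
$$
|h|_*:=\sup_{z\ne0}|z|^{-\alpha/2}\|h(\cdot+z)-h\|_1 .
$$
By Plancherel's theorem, $\|w(\cdot+z)-w\|_2\le c|z|^{\alpha/2}\|w\|_{\dot H}$. Hence
\begin{equation}\label{e:prod}
|w_1w_2|_*\le c\big(\|w_1\|_2\|w_2\|_{\dot H}+\|w_1\|_{\dot H}\|w_2\|_2\big),\qquad
|w^2F|_*\le c\|F\|_{C^1}\|w\|_2\|w\|_H .
\end{equation}

\begin{lem}\label{L:mult}
Let $1-\alpha\le\gamma<1$ and $\ell>0$. Let $\beta$ be a tempered vector distribution such that $\beta^{(\ell)}$ is bounded and $\|\nabla\beta^{(r)}\|_\infty\le Mr^{\gamma-1}$ for $r\le\ell$. For $h\in L^1$ with $|h|_*<\infty$, the limit $(\beta,h):=\lim_{r\to0}(\beta^{(r)},h)$ exists, and
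$$
|(\beta-\beta^{(\ell)},h)|\le cM\ell^{\gamma+\alpha/2}|h|_* .
$$
If $\gamma>0$, then also $\|\beta-\beta^{(\ell)}\|_\infty\le cM\ell^\gamma$. Here $c=c(d,\alpha,\gamma)$.
\end{lem}

\begin{proof}
Put $r'=r/\sqrt2$. Then
$$
\partial_r\beta^{(r)}=2r\Delta\beta^{(r)}=2r\sum_i\partial_iG_{r'}*\partial_i\beta^{(r')},
$$
so $\|\partial_r\beta^{(r)}\|_\infty\le cMr^{\gamma-1}$. Integration in $r$ proves the last assertion.

Since $\int\nabla G_r=0$,
$$
\|\nabla h^{(r)}\|_1\le\int|\nabla G_r(z)|\,\|h(\cdot-z)-h\|_1\,dz\le cr^{\alpha/2-1}|h|_* .
$$
Therefore
$$
|(\partial_r\beta^{(r)},h)|=2r|(\nabla\beta^{(r')},\nabla h^{(r')})|\le cMr^{\gamma+\alpha/2-1}|h|_* .
$$
This is integrable over $(0,\ell)$, because $\gamma+\alpha/2\ge1-\alpha/2>0$.
\end{proof}

\section{Estimates for the truncated operator}

The following condition covers the drifts of both Theorem \ref{T:char} and Theorem \ref{T:div} at unit scale.

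\medskip\noindent
{\bf Condition (A).} The drift $b$ is regular. There are constants $\Lambda\ge1$ and $\eps\in(0,1]$, a function $m\in C_b^\infty(\R^d)$, a regular vector field $v$ and a function $\kappa\ge1$ on $[0,1]$ such that, for $t\in[0,1]$:
\begin{enumerate}
\item[(A1)] $\Lambda^{-1}\le m\le\Lambda$ and $|\Delta^{\alpha/2}m-\dv(mb(t))|\le\Lambda$;
\item[(A2)] $\|\nabla v(t)\|_\infty\le\kappa(t)$, and $\int_I\kappa\le\Lambda|I|^\eps$ for every interval $I\subset[0,1]$;
\item[(A3)] for all Schwartz functions $w$ and all $F\in C^1_b(\R^d;\R^d)$,
$$
\big|\big(m(b(t)-v(t)),\,w^2F\big)\big|\le\|F\|_{C^1}\big(\kappa(t)^{1/2}\|w\|_2\|w\|_H+\kappa(t)\|w\|_2^2\big).
$$
\end{enumerate}

We assume (A) in this section. Let $\xi_{s,t}$ be the flow of $v$ from time $s$ to time $t$. By (A2), it is bi-Lipschitz with constant $e^\Lambda$ for $s,t\in[0,1]$. Since $L_0=\Delta^{\alpha/2}-\sJ+\lambda$, (A1) gives
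\begin{equation}\label{e:Lm}
|\LL_t^{0*}m|\le c\,m .
\end{equation}

Fix $\nu\in\R$ and an integral curve $\xi(\cdot)$ of $v$, and set
$$
\psi(t,x):=\nu\log\langle x-\xi(t)\rangle .
$$
Then
\begin{equation}\label{e:psi}
|\nabla\psi|+|\nabla^2\psi|\le c,\qquad|\partial_t\psi+v\cdot\nabla\psi|\le|\nu|\kappa(t).
\end{equation}
Constants in this section depend only on $d,\alpha,\Lambda,\eps$ and $\nu$. In particular, they depend neither on the curve nor on the exponent $k$ below.

\begin{lem}\label{L:energy}
Let $k\ge2$ be an even integer and $i\in\{1,k-1\}$. Let $u\ge0$ be a Schwartz function, and put $w=u^{k/2}$. Then
$$
k\int m\,e^\psi u^{k-i}\,\LL_t^0(e^{-\psi}u^i)\,dx-k\int mu^k\,\partial_t\psi\,dx\le-c_1\|w\|_H^2+c_2k^2\kappa(t)\|w\|_2^2 .
$$
\end{lem}

\begin{proof}
Put $\sigma=i/k$. For $x,y\in\R^d$, write
$$
A=w(x),\qquad B=w(y),\qquad N=A^{2-2\sigma}B^{2\sigma},\qquad\delta=\psi(t,x)-\psi(t,y).
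$$
The jump part of the first integral has the integrand $(e^\delta N-A^2)m(x)J_0(x-y)$, and
$$
e^\delta N-A^2=\sigma(B^2-A^2)+\big[N-(1-\sigma)A^2-\sigma B^2\big]+(e^\delta-1)(N-A^2)+(e^\delta-1)A^2 .
$$
For the drift part, $e^\psi u^{k-i}\nabla(e^{-\psi}u^i)=\sigma\nabla(w^2)-w^2\nabla\psi$. So the first integral equals
$$
\sigma\int m\LL_t^0(w^2)\,dx+I_1+I_2+\int mw^2e^\psi L_0e^{-\psi}\,dx-\int mw^2\,b\cdot\nabla\psi\,dx,
$$
where $I_1$ and $I_2$ come from the second and third terms of the identity. We estimate these five terms.

By \eqref{e:Lm} and \eqref{e:psi}, the first and fourth are at most $c\|w\|_2^2$.

If $\sigma\le1/2$, the inequality of arithmetic and geometric means gives
$$
N=(A^2)^{1-2\sigma}(AB)^{2\sigma}\le(1-2\sigma)A^2+2\sigma AB .
$$
The case $\sigma\ge1/2$ is symmetric. In both cases the square bracket is at most $-(A-B)^2/k$, so $I_1\le-\EE(w)/(\Lambda k)$.

The number $N$ lies between $A^2$ and $B^2$, and $|e^\delta-1|\le c|x-y|$ when $|x-y|\le1$. By the Cauchy--Schwarz inequality,
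$$
|I_2|\le c\iint|x-y|\,|A-B|\,(A+B)J_0(x-y)\,dx\,dy\le c\|w\|_2\,\EE(w)^{1/2}.
$$

We combine the fifth term with the term containing $\partial_t\psi$. By \eqref{e:psi}, and (A3) with $F=\nabla\psi$,
$$
\Big|\int mw^2(\partial_t\psi+b\cdot\nabla\psi)\,dx\Big|\le c\kappa^{1/2}\|w\|_2\|w\|_H+c\kappa\|w\|_2^2 .
$$

Thus the left side in the lemma is at most
$$
-\Lambda^{-1}\EE(w)+ck\kappa^{1/2}\|w\|_2\|w\|_H+ck\kappa\|w\|_2^2 .
$$
Young's inequality and $\EE(w)+\|w\|_2^2\asymp\|w\|_H^2$ finish the proof.
\end{proof}

\begin{lem}\label{L:moser}
Let $k\in\{2,4,8,\dots\}$, $0\le s<t\le1$ and $\tau=t-s$. For every Schwartz function $f\ge0$,
$$
\|e^{\psi(s)}Q_{s,t}f\|_\infty\le\Gamma\|e^{\psi(t)}f\|_k,\qquad
\|e^{-\psi(t)}Q_{s,t}^*f\|_\infty\le\Gamma\|e^{-\psi(s)}f\|_k,
$$
where $\Gamma:=c\,\tau^{-d/(\alpha k)}\exp(ck\tau^\eps)$.
\end{lem}

\begin{proof}
Assume $f\not\equiv0$. For $r\in[0,\tau]$, let $u(r)$ be either
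$$
e^{\psi(t-r)}Q_{t-r,t}f\qquad\text{or}\qquad e^{-\psi(s+r)}m^{-1}Q^*_{s,s+r}f .
$$
For an even integer $n\geq 2$, put $N_n(r):=\int mu(r)^n\,dx$. By \eqref{e:kolm}, $N_n'$ is the left side of Lemma \ref{L:energy} with exponent $n$. Here $i=1$ in the first case and $i=n-1$ in the second. Hence
\begin{equation}\label{e:ode}
N_n'\le-c_1\|u^{n/2}\|_H^2+c_3n^2\bar\kappa\,N_n,
\end{equation}
where $\bar\kappa(r)$ is $\kappa(t-r)$ or $\kappa(s+r)$, respectively.

Let $n\ge4$ be a power of $2$, and let $I=[r_0,r_1]\subset[0,\tau]$. By \eqref{e:ode} with exponent $n/2$, and by (A2),
$$
N_{n/2}(r)\le Y:=\exp(cn^2|I|^\eps)N_{n/2}(r_0)\qquad\text{for } r\in I .
$$
By \eqref{e:nash}, $\|u^{n/2}\|_H^2\ge cN_n^{1+\alpha/d}Y^{-2\alpha/d}$ on $I$. So the function $z(r):=N_n(r)\exp(-c_3n^2\int_{r_0}^r\bar\kappa)$ satisfies
$$
z'\le-cz^{1+\alpha/d}Y^{-2\alpha/d}.
$$
It follows that $z(r_1)\le c|I|^{-d/\alpha}Y^2$, and therefore
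$$
N_n(r_1)^{1/n}\le(c|I|^{-d/\alpha})^{1/n}\exp(cn|I|^\eps)\,N_{n/2}(r_0)^{2/n}.
$$

Apply this with $n_l=2^lk$, $l\ge1$, on consecutive intervals $I_l$ of length $(4^{1/\eps}-1)4^{-l/\eps}\tau$. These intervals fill $[0,\tau)$, and
$$
\sum_l\frac1{n_l}=\frac1k,\qquad\sum_l\frac l{n_l}=\frac2k,\qquad\sum_ln_l|I_l|^\eps\le ck\tau^\eps .
$$
The product of the resulting factors is thus at most $\Gamma$. Since $u$ is jointly continuous, we obtain $\|u(\tau)\|_\infty\le\Gamma N_k(0)^{1/k}$ in the limit. As $m\asymp1$, both assertions follow.
\end{proof}

To control short times, we let the exponent $k$ depend on $t-s$.

\begin{lem}\label{L:Q}
For $0\le s\le t\le1$ and $x,y\in\R^d$, the following hold.
\begin{enumerate}
\item[\rm(i)] $Q_{0,1}(x,dz)\le c\,\Phi(z-\xi_{0,1}(x))\,dz$.
\item[\rm(ii)] $\displaystyle\int\langle z-\xi_{s,t}(x)\rangle^{d+\alpha}Q_{s,t}(x,dz)+\int\langle z-\xi_{t,s}(y)\rangle^{d+\alpha}Q^*_{s,t}(y,dz)\le c$.
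\item[\rm(iii)] $Q_{s,t}1=1$ and $c^{-1}\le Q_{s,t}^*1\le c$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take $k=2$, $\nu=-d-\alpha$ and the curve with $\xi(0)=x$. Use the first inequality of Lemma \ref{L:moser} on $[0,\frac12]$, and the dual of the second on $[\frac12,1]$. For Schwartz $f\ge0$, this gives
$$
Q_{0,1}f(x)\le c\|e^{\psi(1/2)}Q_{1/2,1}f\|_2\le c\|e^{\psi(1)}f\|_1 .
$$

(ii) We may assume $\tau=t-s>0$. Let $k$ be a power of $2$ in $[2\tau^{-\eps},4\tau^{-\eps}]$. Then
$$
\Gamma\le c\exp\Big(\frac d{2\alpha}\tau^\eps\log\frac1\tau\Big)\le c .
$$
Take $\nu=-2d-\alpha$ and the curve with $\xi(s)=x$. In the first inequality of Lemma \ref{L:moser}, let $f$ increase to $\langle\cdot-\xi(t)\rangle^{d+\alpha}$. The first integral is then at most $c\|\langle\cdot\rangle^{-d}\|_k$, which is bounded uniformly in $k\ge2$. For the second integral, use the second inequality with $\nu=2d+\alpha$ and the curve with $\xi(t)=y$.

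(iii) The first identity is clear. By \eqref{e:kolm} and \eqref{e:Lm}, $|\partial_sQ^*_{s,t}m|\le cQ^*_{s,t}m$. Hence $Q^*_{s,t}m\asymp m\asymp1$, and so $Q^*_{s,t}1\asymp1$.
\end{proof}

\section{Upper and lower bound estimates}

For $0\le s\le t\le1$, define
$$
\sF_{s,t}f(x):=\int\Phi(y-\xi_{s,t}(x))f(y)\,dy .
$$
Note that $\sJ\asymp\sF_{s,s}$. The next lemma shows that this family of operators absorbs each factor in \eqref{e:series}.

\begin{lem}\label{L:absorb}
Assume {\rm(A)}. For $0\le r\le s\le t\le1$,
$$
Q_{r,s}\sF_{s,t}\asymp\sF_{r,t}\asymp\sF_{r,s}Q_{s,t},\qquad\sF_{r,s}\sF_{s,t}\le c\,\sF_{r,t}.
$$
\end{lem}

\begin{proof}
The kernel of $Q_{r,s}\sF_{s,t}$ is $\int\Phi(y-\xi_{s,t}(z))\,Q_{r,s}(x,dz)$. Put $W(z)=\langle z-\xi_{r,s}(x)\rangle^{d+\alpha}$. By \eqref{e:peetre} and the Lipschitz bound for the flow,
$$
c^{-1}W(z)^{-1}\le\frac{\Phi(y-\xi_{s,t}(z))}{\Phi(y-\xi_{r,t}(x))}\le c\,W(z).
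$$
Let $\mu=Q_{r,s}(x,\cdot)$. Lemma \ref{L:Q} and the Cauchy--Schwarz inequality give
$$
\int W\,d\mu\le c,\qquad\int W^{-1}d\mu\ge\frac{\mu(\R^d)^2}{\int W\,d\mu}\ge c^{-1}.
$$
This proves the first comparison.

The kernel of $\sF_{r,s}Q_{s,t}$ is $\int\Phi(z-\xi_{r,s}(x))\,Q^*_{s,t}(y,dz)$. Repeat the argument with $\mu=Q^*_{s,t}(y,\cdot)$ and $W(z)=\langle z-\xi_{t,s}(y)\rangle^{d+\alpha}$. It shows that this kernel is comparable to
$$
\Phi(\xi_{t,s}(y)-\xi_{r,s}(x))\asymp\Phi(y-\xi_{r,t}(x)).
$$

Finally, $\Phi(y-\xi_{s,t}(z))\asymp\Phi(\xi_{t,s}(y)-z)$. By \eqref{e:3P}, the kernel of $\sF_{r,s}\sF_{s,t}$ is therefore at most $c\,\Phi(\xi_{t,s}(y)-\xi_{r,s}(x))$.
\end{proof}

\begin{thm}\label{T:unit}
Under {\rm(A)}, $P_{0,1}\asymp\sF_{0,1}$, with constants that depend only on $d,\alpha,\Lambda$ and $\eps$.
\end{thm}

\begin{proof}
Lemma \ref{L:absorb} gives $\sJ Q_{s,t}\asymp\sF_{s,t}$. By the same lemma, the $n$th integrand in \eqref{e:series} is at most $c^n\sF_{0,1}$, and for $n=1$ it is at least $c^{-1}\sF_{0,1}$. Also, $Q_{0,1}\le c\,\sF_{0,1}$ by Lemma \ref{L:Q}(i). All terms of the series are positive, so
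$$
c^{-1}e^{-\lambda}\sF_{0,1}\le P_{0,1}\le e^{-\lambda}\Big(c+\sum_{n\ge1}\frac{c^n}{n!}\Big)\sF_{0,1}. \qedhere
$$
\end{proof}

As in the classical theory \cite{FS}, two-sided bounds imply H\"older continuity.

\begin{lem}\label{L:holder}
Let $b$ be regular. Suppose that for all $s\le s'<t'\le t$ there is an $M$-Lipschitz map $\vartheta_{s',t'}$ of $\R^d$ such that
$$
M^{-1}\varrho(t'-s',y-\vartheta_{s',t'}(x))\,dy\le P_{s',t'}(x,dy)\le M\varrho(t'-s',y-\vartheta_{s',t'}(x))\,dy .
$$
Then there is $\eta=\eta(d,\alpha,M)\in(0,1)$ such that, for bounded Borel $f$,
$$
|P_{s,t}f(x)-P_{s,t}f(x')|\le4(t-s)^{-\eta/\alpha}|x-x'|^\eta\|f\|_\infty .
$$
\end{lem}

\begin{proof}
The assertion is a bound in total variation, so we may take $f\in C_b^\infty$ with $\|f\|_\infty\le1$. Let $u(r)=P_{r,t}f$ and $0<\eta\le\alpha/4$. For $s\le r<t$ and $x\ne x'$, put
$$
D:=(t-r)^{\eta/\alpha}\,\frac{|u(r,x)-u(r,x')|}{|x-x'|^\eta},\qquad\tau:=|x-x'|^\alpha .
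$$
The supremum $S$ of all such $D$ is finite, because $b$ is regular. If $\tau>(t-r)/2$, then $D\le4$.

Suppose $\tau\le(t-r)/2$. The probability measures $\mu=P_{r,r+\tau}(x,\cdot)$ and $\mu'=P_{r,r+\tau}(x',\cdot)$ are both comparable to $\varrho(\tau,y-\vartheta_{r,r+\tau}(x))dy$. Hence $\bar\mu=\mu-\mu\wedge\mu'$ and $\bar\mu'=\mu'-\mu\wedge\mu'$ have a common mass $a\le1-c_0$, where $c_0=c_0(d,\alpha,M)>0$. Moreover,
$$
\iint|y-y'|^{\alpha/2}\,\bar\mu(dy)\bar\mu'(dy')\le ca\tau^{1/2}.
$$
If $a=0$, then $D=0$. Otherwise, by Jensen's inequality,
\begin{align*}
|u(r,x)-u(r,x')|&\le\frac1a\iint|u(r+\tau,y)-u(r+\tau,y')|\,\bar\mu(dy)\bar\mu'(dy')\\
&\le S\,(t-r-\tau)^{-\eta/\alpha}\,a^{1-2\eta/\alpha}c^{2\eta/\alpha}\tau^{\eta/\alpha}.
\end{align*}
Thus $D\le(2c^2)^{\eta/\alpha}(1-c_0)^{1/2}S$. For small $\eta$ the factor in front of $S$ is less than $1$, and so $S\le4$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T:div}]
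The scaling \eqref{e:scale} preserves the $L^q$ norm of $r\mapsto[b(r)]_\gamma$, and it turns $b^{(\ell)}$ into $\widetilde b^{(1)}$. So we may take $[s,t]=[0,1]$.

We verify (A) with $m=1$ and $v=b^{(1)}$. Condition (A1) holds because $\dv b=0$. Also, $\|\nabla v(r)\|_\infty\le[b(r)]_\gamma$. If $q>2$, take
$$
\kappa=c(1+[b]_\gamma^2),\qquad\eps=1-2/q .
$$
Then (A2) follows from H\"older's inequality, and (A3) from Lemma \ref{L:mult} and \eqref{e:prod}. If $q\le2$, then $\gamma\ge1-\alpha/2>0$, so $\|b-v\|_\infty\le c[b]_\gamma$ by Lemma \ref{L:mult}. In this case take
$$
\kappa=c(1+[b]_\gamma),\qquad\eps=1-1/q .
$$
Theorem \ref{T:unit} now gives \eqref{e:flow} for every $x$ and almost every $y$. The same holds on each subinterval, and the corresponding maps $\theta$ are $e^K$-Lipschitz.

Lemma \ref{L:holder} therefore applies to $P$. Since $\dv b=0$, the adjoint $P^*$ is the family of transition operators for the time reversal of $-b$. So the lemma applies to $P^*$ as well. Let $\bar p$ be a jointly Borel density of $P_{1/3,2/3}$ that is bounded by $c$. Then
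$$
p(0,x;1,y):=\iint P_{0,1/3}(x,dz)\,\bar p(z,z')\,P^*_{2/3,1}(y,dz')
$$
is a density of $P_{0,1}$ that satisfies \eqref{e:hol}. By continuity, \eqref{e:flow} holds everywhere.
\end{proof}

\section{Necessary and sufficient conditions}

In this section, $\alpha\in(1,2)$ and $b\in L^1_{loc}$ does not depend on time. We will use that
$$
\int|z|\varrho(t,z)\,dz=ct^{1/\alpha}.
$$

\begin{lem}\label{L:suff}
In Theorem \ref{T:char}, {\rm(ii)} implies {\rm(i)}, with $C_1=C_1(d,\alpha,\Lambda)$. If $m=1$ and $\dv b=0$, the heat kernel can be chosen to preserve Lebesgue measure.
\end{lem}

\begin{proof}
First suppose that $m$ and $b$ are in $C_b^\infty$. Fix a finite $\tau\le T$. Rescale $b$ by \eqref{e:scale}, and replace $m$ by $m(\tau^{1/\alpha}\cdot)$. The new pair satisfies (A1), and $\|(mb)^{(r)}\|_\infty\le\Lambda r^{1-\alpha}$ for $r\le1$. Hence
$$
\|(mb)^{(1)}\|_\infty\le\Lambda,\qquad\|\nabla(mb)^{(r)}\|_\infty\le c\Lambda r^{-\alpha}\quad\text{for }r\le1 .
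$$
By Lemma \ref{L:mult} and \eqref{e:prod}, Condition (A) holds with $v=0$, a constant $\kappa$ and $\eps=1$. Theorem \ref{T:unit} gives \eqref{e:two} at time $\tau$.

In general, for large $n$ set
$$
m_n:=m^{(1/n)},\qquad b_n:=(mb)^{(1/n)}/m_n .
$$
These functions are in $C_b^\infty$. They satisfy (ii) with the same $\Lambda$, because \eqref{e:cond} is linear in the pair $(m,mb)$ and is preserved by convolution with $G_{1/n}$. Also, $m_n\to m$ almost everywhere and $m_nb_n\to mb$ in $L^1_{loc}$. So $b_n\to b$ in $L^1_{loc}$.

Let $P^n_t$ be the semigroup of \eqref{e:sde} with drift $b_n$. It satisfies \eqref{e:two} uniformly in $n$. For $f\in C_c^1$ and $t,h\le T$,
$$
|P^n_tf|\le C_1\,\varrho(t,\cdot)*|f|,\qquad\|P^n_{t+h}f-P^n_tf\|_\infty\le ch^{1/\alpha}\|\nabla f\|_\infty .
$$
By Lemma \ref{L:holder}, the functions $P_t^nf$ are equicontinuous for each $t>0$. The Arzel\`a--Ascoli theorem and a diagonal argument give a subsequence along which $P^n_tf\to P_tf$ uniformly, for all $t\le T$ and all continuous $f$ vanishing at infinity. By the semigroup property, the convergence extends to all $t$.

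The limit is a Feller semigroup that satisfies \eqref{e:two}. It is conservative, because the upper bound makes the kernels tight. The upper bound also gives
$$
\|P_tf-f\|_1\le C_1\int\varrho(t,z)\|f(\cdot+z)-f\|_1\,dz,\qquad t\le T .
$$
So $P_t$ is strongly continuous on $L^1$.

By dominated convergence, $P^n_tf\to P_tf$ in $L^1$ for $f\in C_c^1$ and $t\le T$. The operators are uniformly bounded on $L^1$, so the same holds for all $f\in L^1$. For $f\in C_c^\infty$, we have $\LL^{b_n}f\to\LL^bf$ in $L^1$. Thus \eqref{e:gen}, which holds for $P^n$ by It\^o's formula, passes to the limit for $t\le T$. It extends to all $t$ by the semigroup property.

If $m=1$ and $\dv b=0$, then each $P^n_t$ preserves Lebesgue measure, and so does $P_t$.
\end{proof}

The converse rests on the next lemma, which uses only the upper bound.

\begin{lem}\label{L:nec}
Let $p$ be a heat kernel of $\LL^b$, and let $0\le m\le M$. Suppose that
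$$
p(t,x,y)\le M\varrho(t,y-x),\qquad\|P_t^*m-m\|_\infty\le Mt/T\qquad\text{for }0<t\le T .
$$
Then $mb$ is tempered, and $\|(mb)^{(r)}\|_\infty\le c(d,\alpha,M)\,r^{1-\alpha}$ for $0<r\le T^{1/\alpha}$.
\end{lem}

\begin{proof}
For $f,g\in C_c^\infty$, put $U(t):=(P_tf-f,\,mg)$. By \eqref{e:gen}, $U(t)/t\to(\LL^bf,mg)$ as $t\to0$. For $t\le T$,
\begin{equation}\label{e:n1}
\|P_tf-f\|_\infty\le ct^{1/\alpha}\|\nabla f\|_\infty .
\end{equation}
Furthermore,
$$
P_t^*(mg)(y)-m(y)g(y)=\int m(x)p(t,x,y)(g(x)-g(y))\,dx+g(y)(P_t^*m-m)(y),
$$
and hence
\begin{equation}\label{e:n2}
\|P_t^*(mg)-mg\|_1\le c\big(t^{1/\alpha}\|\nabla g\|_1+tT^{-1}\|g\|_1\big).
\end{equation}
The semigroup property gives
$$
U(2t)-2U(t)=\big(P_tf-f,\ P_t^*(mg)-mg\big).
$$
With $t_l=2^{-l}t$, it follows from \eqref{e:n1} and \eqref{e:n2} that
$$
\Big|\frac{U(t_l)}{t_l}-\frac{U(t_{l+1})}{t_{l+1}}\Big|\le c\|\nabla f\|_\infty\big(t_l^{2/\alpha-1}\|\nabla g\|_1+t_l^{1/\alpha}T^{-1}\|g\|_1\big).
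$$
These bounds are summable over $l\ge0$, because $\alpha<2$. We estimate $U(t)/t$ itself by \eqref{e:n1}, and take $t=r^\alpha\le T$. This yields
\begin{equation}\label{e:n3}
|(\LL^bf,mg)|\le c\|\nabla f\|_\infty\big(r^{1-\alpha}\|g\|_1+r^{2-\alpha}\|\nabla g\|_1\big).
\end{equation}

Choose $\chi\in C_c^\infty$ with $\chi(x)=x_i$ on the unit ball, and let $f=R\chi(\cdot/R)$. Then $\|\nabla f\|_\infty$ does not depend on $R$, and $\|\Delta^{\alpha/2}f\|_\infty=cR^{1-\alpha}\to0$ as $R\to\infty$. For large $R$, the function $b\cdot\nabla f$ equals the $i$th component $b^i$ on the support of $g$. So \eqref{e:n3} gives
$$
|(mb^i,g)|\le c\big(r^{1-\alpha}\|g\|_1+r^{2-\alpha}\|\nabla g\|_1\big).
$$
Thus $mb$ extends to a continuous functional on $W^{1,1}$. Now take $g=G_r(x-\cdot)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T:char}]
By Lemma \ref{L:suff}, it remains to show that (i) implies (ii). By \eqref{e:two}, $P_t^*1\asymp1$ for $t\le T$. For finite $S\le T$, put
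$$
m_S:=\frac1S\int_0^SP_s^*1\,ds,
$$
where the integral is taken in the weak-$*$ sense. Then $m_S\asymp1$. For $t\le S$,
$$
\|P_t^*m_S-m_S\|_\infty=\frac1S\Big\|\int_0^t(P_S^*P_s^*1-P_s^*1)\,ds\Big\|_\infty\le\frac{ct}S .
$$
If $T<\infty$, let $m=m_T$. If $T=\infty$, let $m$ be a weak-$*$ limit point of $m_S$ as $S\to\infty$. In both cases $m\asymp1$ and $\|P_t^*m-m\|_\infty\le ct/T$ for $t\le T$.

For $f\in C_c^\infty$, \eqref{e:gen} now gives
$$
|(m,\LL^bf)|=\lim_{t\to0}t^{-1}|(P_t^*m-m,f)|\le cT^{-1}\|f\|_1 .
$$
This is the first inequality in \eqref{e:cond}. The second is Lemma \ref{L:nec}. All constants depend only on $d,\alpha$ and $C_1$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{C:div}]
Lemma \ref{L:suff}, with $m=1$ and $T=\infty$, shows that (a) implies (b). Clearly (b) implies (c). Lemma \ref{L:nec}, with $m=1$ and $T=\infty$, shows that (c) implies (a).
\end{proof}

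\section{Singular divergence-free drifts}

In this section, $\alpha\in(0,2)$ and $b$ satisfies the assumptions of Theorem \ref{T:sing}. By the first estimate in the proof of Lemma \ref{L:mult}, every $b^{(r)}$ is bounded. Uniqueness follows from a commutator estimate in the manner of \cite{CET}.

\begin{lem}\label{L:uniq}
An energy solution with terminal value $0$ vanishes identically.
\end{lem}

\begin{proof}
By Lemma \ref{L:mult} and \eqref{e:prod}, $|(b,u\nabla\phi)|\le c\|u\|_H\|\phi\|_{H^2}$. So $\partial_su$ is locally square integrable in time with values in $H^{-2}$, and we may test the equation with $u^{(\ell)}$. Since $(u,\Delta^{\alpha/2}u^{(\ell)})\le0$,
\begin{equation}\label{e:flux}
\tfrac12\big(u(s),u(s)^{(\ell)}\big)\le\int_s^t\big|\big(b(r),\,u(r)\nabla u(r)^{(\ell)}\big)\big|\,dr .
\end{equation}

Fix $r$ and write $w=u(r)\in H^{\alpha/2}$. As $\dv b=0$, we have $(b-b^{(\ell)},w^{(\ell)}\nabla w^{(\ell)})=0$. Therefore
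$$
(b,w\nabla w^{(\ell)})=\big(b-b^{(\ell)},(w-w^{(\ell)})\nabla w^{(\ell)}\big)+\big(b^{(\ell)},w\nabla w^{(\ell)}\big)=:\Pi_1+\Pi_2 .
$$
We have $\|\nabla w^{(\ell)}\|_{\dot H}\le c\ell^{-1}\|w\|_{\dot H}$. So Lemma \ref{L:mult} and \eqref{e:prod} give
$$
|\Pi_1|\le cK\|w\|_{\dot H}\big(\ell^{-\alpha/2}\|w-w^{(\ell)}\|_2+\ell^{1-\alpha/2}\|\nabla w^{(\ell)}\|_2\big).
$$

For $\Pi_2$, consider the symmetric kernel
$$
R(x,y):=(b^{(\ell)}(x)-b^{(\ell)}(y))\cdot\nabla G_\ell(x-y).
$$
It satisfies $\int R(x,y)dy=0$, because $\dv b^{(\ell)}=0$. Hence
$$
\Pi_2=\frac12\iint R(x,y)w(x)w(y)\,dx\,dy=-\frac14\iint R(x,y)(w(x)-w(y))^2\,dx\,dy .
$$
Since $\|\nabla b^{(\ell)}\|_\infty\le K\ell^{-\alpha}$,
$$
|\Pi_2|\le K\int|z|\,|\nabla G_1(z)|\,\ell^{-\alpha}\|w(\cdot+\ell z)-w\|_2^2\,dz .
$$

By Plancherel's theorem and dominated convergence, the bounds for $\Pi_1$ and $\Pi_2$ are at most $cK\|w\|_{\dot H}^2$ and tend to $0$ as $\ell\to0$. Letting $\ell\to0$ in \eqref{e:flux} gives $u(s)=0$.
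\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T:sing}]
Let $b_n$ be the convolution in time of $b^{(1/n)}$ with a standard mollifier of width $1/n$. Then $b_n$ is regular and divergence-free, and $[b_n(t)]_{1-\alpha}\le K$. For each $\ell>0$, the fields $b_n^{(\ell)}$ are uniformly bounded and uniformly Lipschitz in $x$, and they converge to $b^{(\ell)}$ almost everywhere. In particular, the corresponding maps $\theta^n_{s,t}$ converge to $\theta_{s,t}$.

Let $p_n$ be the density given by Theorem \ref{T:div} for $b_n$, and put $u_n(s,x)=\int p_n(s,x;t,y)f(y)dy$. Then $u_n$ satisfies \eqref{e:weak} with drift $b_n$, and
$$
\|u_n(s)\|_2^2+2\int_s^t\|u_n(r)\|_{\dot H}^2\,dr=\|f\|_2^2 .
$$
This is the usual energy identity for smooth $f$, and it extends to $f\in L^2$ by density. By Lemma \ref{L:mult}, the $u_n$ are equicontinuous in time with values in $H^{-2}$. So every subsequence has a further subsequence along which $u_n(s)\to u(s)$ weakly in $L^2$ for all $s$. The limit is weakly continuous and has finite energy.

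To pass to the limit in \eqref{e:weak}, split $b_n=b_n^{(\ell)}+(b_n-b_n^{(\ell)})$, and split $b$ in the same way. For fixed $\ell$, the terms containing $b_n^{(\ell)}$ converge. By Lemma \ref{L:mult} and the energy bound, the other terms are $O(\ell^{1-\alpha/2})$ uniformly in $n$. Thus $u$ is an energy solution. By Lemma \ref{L:uniq} it is the only one, and the whole sequence converges.

For fixed $s<t$, the functions $p_n(s,\cdot;t,\cdot)$ are uniformly bounded and equicontinuous, by \eqref{e:flow} and \eqref{e:hol}. We have just shown that they converge in the sense of distributions. Hence they converge locally uniformly to a function $p$ that satisfies \eqref{e:flow} and \eqref{e:hol}. By the upper bound and dominated convergence, $p$ represents $u$, has total mass one in $y$, and satisfies the Chapman--Kolmogorov equation.
\end{proof}

\end{document}
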